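\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ue}{\mathbf{e}}
\newcommand{\ip}[2]{\langle #1, #2\rangle}
\newcommand{\lev}{\operatorname{lev}}

\title{A Doubly Logarithmic Bound for Flow Time Scheduling\\ and 2-Sparse Prefix Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that any sequence of $n$ vectors with at most two non-zero entries each, all in $[-1,1]$, can be signed so that every prefix sum has $\ell_\infty$-norm $O((\log\log n)^2)$. The previous best bound was Banaszczyk's $O(\sqrt{\log n})$.

Through the reduction of Bansal, Rohwedder and Svensson, it follows that the standard LP relaxations for unrelated machines have integrality gap $O((\log\log n)^2)$ for max flow time and $O((\log\log n)^2\log P)$ for total flow time. In both cases the factor $(\log\log n)^2$ replaces a factor $\sqrt{\log n}$. The proof is non-constructive, but it yields polynomial time estimates of the optimum within these factors.
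\end{abstract}

\section{Introduction}

This paper gives an exponentially smaller bound on the prefix discrepancy of $2$-sparse vectors, and with it better integrality gaps for two classic flow time problems.

In the \emph{unrelated machine model} there are $n$ jobs and $m$ machines. Job $j$ is released at time $r_j$ and needs $p_{ij}$ units of time if it is assigned to machine $i$. Jobs may be preempted, but they cannot change machines. The flow time of a job is its completion time minus its release time, and we wish to minimize either the largest flow time or the sum of all flow times. We write $P$ for the ratio of the largest finite processing time to the smallest.

Bansal and Kulkarni~\cite{BK15} gave approximation guarantees of $O(\log n)$ for max flow time and $O(\log n\log P)$ for total flow time. Bansal, Rohwedder and Svensson~\cite{BRS22} lowered the integrality gaps to $O(\sqrt{\log n})$ and $O(\sqrt{\log n}\log P)$, and these have remained the best bounds. The known hardness factors are $3/2$~\cite{LST90} and $\Omega(\log P/\log\log P)$~\cite{GK07,GKM08}.

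\paragraph{Prefix discrepancy.}
The \emph{prefix discrepancy} of a sequence $v_1,\dots,v_n\in\R^m$ is
\[
\min_{\eps\in\{-1,1\}^n}\ \max_{t\le n}\ \|\eps_1v_1+\dots+\eps_tv_t\|_\infty .
\]
The factor $\sqrt{\log n}$ above is Banaszczyk's bound~\cite{Ban12} on this quantity for vectors of bounded $\ell_1$-norm, the \emph{prefix Beck-Fiala} setting. The reduction in~\cite{BRS22} only produces vectors with two non-zero entries, one for each of two machines that share a job. It is conjectured there that such vectors have constant prefix discrepancy. This holds for entries in $\{-1,0,1\}$, but for general entries nothing better than Banaszczyk's bound was known.

\paragraph{An illustrative example.}
Take a central machine and $K\approx\log n$ leaf machines. Every $2^k$ steps, release a job that can go to the center or to leaf $k$. The balance of the jobs of type $k$ changes by one unit with each arrival. If each type is rounded on its own, then these $K$ fluctuations live on different time scales and can line up at the center.

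The remedy is to let frequent jobs carry away the errors of rare ones. If the error of type $k$ is spread evenly over the center and the $k-1$ faster leaves, then the center holds only $\sum_{k\le K}1/k=O(\log\log n)$. We show that errors can be spread about this well in every instance, even when the connections between machines keep changing and jobs have different sizes on their two machines.

\subsection{Results}

Our main result concerns the standard LP relaxations, which we recall in Section~\ref{sec:flow}.

\begin{theorem}\label{thm:flow}
On unrelated machines, the assignment LP for max flow time has integrality gap $O((\log\log n)^2)$. The time indexed LP for total flow time has integrality gap $O((\log\log n)^2\cdot\min\{\log n,\log P\})$.
\end{theorem}

It is a consequence of the following discrepancy bound, which holds in every dimension.

\begin{theorem}\label{thm:disc}
Let $v_1,\dots,v_n\in[-1,1]^m$ have at most two non-zero entries each. Then their prefix discrepancy is $O((\log\log n)^2)$.
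\end{theorem}

The proof uses linear feedback: the error made in rounding one job shifts the fractional values of later jobs, and whatever has not yet been compensated is stored on dyadic time intervals of the machines. Choosing the feedback is a convex problem. Our main contribution is to show that it has a solution in which little is stored on any machine at any time and each error has only polylogarithmic total influence. We prove this by duality, with a log-determinant potential taken over a random hierarchy of groups of machines. Given such a solution, a variant of the recent proof of the Koml\'os conjecture~\cite{GFL26,KL26} supplies the signs. It loses a factor that depends on the influence instead of on $n$.

\paragraph{Algorithmic aspects.}
Solving the LPs estimates the optimal values in polynomial time, within the factors of Theorem~\ref{thm:flow}. We do not obtain approximation algorithms, because we know no efficient version of the signing step (Lemma~\ref{lem:sign}). For finding schedules, the best guarantees we are aware of are $O(\sqrt{\log n})$ and $O(\sqrt{\log n}\log P)$. They follow by using Aden-Ali's algorithm~\cite{AA26} in the reduction of~\cite{BRS22}.

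\paragraph{Conjectures for prefix discrepancy.}
Whether $2$-sparse vectors have constant prefix discrepancy remains open. Our argument also does not improve Banaszczyk's bound for general vectors of bounded $\ell_1$-norm. It uses that a $2$-sparse vector relates just two machines, which can then be placed in a common group.

\subsection{Outline}

Section~\ref{sec:flow} derives Theorem~\ref{thm:flow} from Theorem~\ref{thm:disc}. Section~\ref{sec:prefix} reduces Theorem~\ref{thm:disc} to a routing theorem and a signing lemma. The signing lemma is proved in Section~\ref{sec:sign}. For the routing theorem, we write down and simplify the dual in Section~\ref{sec:dual} and bound it in Section~\ref{sec:potential}.

\subsection{Related work}

\paragraph{Flow time.}
Liu and Reis~\cite{LR26} proved a constant prefix bound for the weighted chairman assignment problem. It gives a $3$-approximation for max flow time when a job may use any machine that has not closed by its release time. B\'erczi, Liu, Reis and Tarnawski~\cite{BLRT26} study a matroid generalization of prefix rounding and prove an $O(\log n)$ bound for it.

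\paragraph{Prefix discrepancy.}
Guo, Fang and Lu~\cite{GFL26} proved the Koml\'os conjecture, which concerns only the final sum. For prefixes of vectors of bounded $\ell_2$-norm, Kintali~\cite{Kin26} gave a lower bound of $\Omega(\sqrt{\log\log n})$, and $O(\sqrt{\log n})$ is still the best upper bound that is uniform in the dimension; see the discussion in~\cite{KL26}. Altschuler and Tikhomirov~\cite{AT26} obtain prefix discrepancy $O(\sqrt d)$ for $d$-sparse vectors when $d$ is slightly larger than $\log n$. For unweighted vectors $\ue_i-\ue_j$, Lei~\cite{Lei26} proved the optimal online bound $O((\log n)^{1/3})$.

\paragraph{Techniques.}
Linear feedback underlies the self-balancing walk of Alweiss, Liu and Sawhney~\cite{ALS21}. Closest to our approach is OpenAI's proof of the Euclidean Steinitz--Bergstr\"om bound~\cite{OAI26}. It extends the method of~\cite{GFL26} to signs with adaptive shifts and applies it to an explicit linear feedback, whose shifts are clipped and then shown to be small. We take this framework from there. Our proof of the shifted signing step follows Karingula and Lovett~\cite{KL26}, and the use of Fisher information to control translations is from Smirnov and Vershynin~\cite{SV26}. The random groups draw on hierarchical and exponentially weighted decompositions~\cite{Bar96,MPX13} and on correlated sampling~\cite{Bro97,KT02}.

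\section{Flow time}\label{sec:flow}

In this section we assume Theorem~\ref{thm:disc} and prove Theorem~\ref{thm:flow}. The reductions are those of~\cite{BRS22}.

\subsection{Max flow time}

The \emph{assignment LP} asks for the smallest $T$ for which there is $x\ge0$ with $\sum_ix_{ij}=1$ for all $j$, with $x_{ij}=0$ whenever $p_{ij}>T$, and with
\begin{equation}\label{eq:lp}
\sum_{j:\,r_j\in[t_1,t_2]}p_{ij}x_{ij}\le t_2-t_1+T\qquad\text{for all $i$ and all }t_1\le t_2 .
\end{equation}
We include the short rounding argument, which is based on the halving technique of~\cite{LSV86}.

\begin{lemma}\label{lem:round}
Let $x$ be a fractional assignment of the jobs $1,\dots,n$, and let $p_{\max}$ be the largest $p_{ij}$ with $x_{ij}>0$. There is an integral assignment $x'$ within the support of $x$ such that, for all $i$ and $t$,
\[
\Big|\sum_{j\le t}p_{ij}(x'_{ij}-x_{ij})\Big|\le O((\log\log n)^2)\cdot p_{\max}.
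\]
\end{lemma}
\begin{proof}
Let $\ell=\lceil\log_2n\rceil$. Round each entry up or down to a multiple of $2^{-\ell}$ so that the entries of each job still sum to one. This changes each prefix by at most $p_{\max}$.

Now suppose that all entries are multiples of $2^{-h}$, where $1\le h\le\ell$. For each job $j$, an even number of entries are odd multiples, and we split the corresponding machines into pairs. For each pair $i,i'$ form the vector $(p_{ij}\ue_i-p_{i'j}\ue_{i'})/p_{\max}$. There are at most $n^2$ such vectors. Order them by job and sign them using Theorem~\ref{thm:disc}. For a positive sign move $2^{-h}$ of job $j$ from $i'$ to $i$, and for a negative sign move it from $i$ to $i'$. All entries become multiples of $2^{-h+1}$, and each prefix changes by $2^{-h}\cdot O((\log\log n)^2)\,p_{\max}$. Summing over $h$ proves the lemma.
\end{proof}

Apply the lemma to an optimal LP solution, with the jobs sorted by release time. The sum in~\eqref{eq:lp} is a difference of two prefixes, and $p_{\max}\le T$. Hence $x'$ satisfies~\eqref{eq:lp} with some $T'=O((\log\log n)^2)\,T$. Let each machine process its jobs in order of release. If job $j$ belongs to a busy period that starts at $t_1$, then~\eqref{eq:lp} with $t_2=r_j$ shows that it completes by $r_j+T'$. This proves the first part of Theorem~\ref{thm:flow}.

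\subsection{Total flow time}

The \emph{time indexed LP} has variables $y_{ijt}\ge0$ for time slots $t\ge r_j$. It minimizes $\sum_{i,j,t}\big(\frac{t-r_j}{p_{ij}}+\frac12\big)y_{ijt}$ subject to $\sum_{i,t}y_{ijt}/p_{ij}=1$ for each job and $\sum_jy_{ijt}\le1$ for each machine and slot. Here we use the reduction as a black box.

\begin{theorem}[{\cite[Sections 3 and 4]{BRS22}}]
Let $g\ge1$ be non-decreasing. Suppose that every sequence of $N$ vectors of sparsity two and $\ell_1$-norm at most one, in any dimension, has prefix discrepancy at most $g(N)$. Then the time indexed LP has integrality gap $O(g(n^{O(1)})\cdot\min\{\log n,\log P\})$.
\end{theorem}

By Theorem~\ref{thm:disc} we may take $g(N)=O((\log\log N)^2)$, which gives the second part of Theorem~\ref{thm:flow}.

\section{Prefix discrepancy of 2-sparse vectors}\label{sec:prefix}

From now on we call the indices $t\in[n]$ \emph{jobs} and the coordinates \emph{machines}, and $\|\cdot\|$ is the Euclidean norm. After appending zero vectors, $n$ is a power of two and exceeds a suitable absolute constant. We set
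\[
Q=(\ln n)^2 .
\]
We use freely that $Q$ is large and that each quantity of order $O(\log n)$ below is at most $Q$.

\subsection{Reducing to entries of similar size}

At the cost of a factor $8$ we may assume that
\begin{equation}\label{eq:normal}
v_t=a_t\ue_{i_t}-b_t\ue_{j_t},\qquad i_t\ne j_t,\qquad a_t,b_t\in(1/2,1].
\end{equation}
To see this, classify each non-zero entry by its sign, by whether it is the first or the second non-zero entry of its vector, and by the integer $q\ge0$ for which its absolute value lies in $(2^{-q-1},2^{-q}]$. Split each coordinate into one copy per class. Scale each copy by $\pm2^q$ so that first entries become positive and second entries negative. A vector with fewer than two non-zero entries receives the missing ones in fresh coordinates. Each original prefix sum is a linear combination of the prefix sums in its copies, with coefficients of total absolute value at most $4\sum_q2^{-q}=8$.

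\subsection{Routing the rounding errors}

A \emph{register} is a pair $e=(i,B)$ of a machine $i$ and a dyadic interval $B\subseteq[n]$. Each $t\in[n]$ lies in at most $Q$ dyadic intervals, and each subinterval of $[n]$ is a disjoint union of at most $Q$ of them.

\begin{definition}{\rm
A \emph{route} for job $s$ consists of real numbers $c^s_t$ for the jobs $t>s$ and $g^s_e$ for the registers $e$, such that for all machines $i$ and all $t\in[n]$,
\begin{equation}\label{eq:route}
\mathbf 1[s\le t]\,v_s(i)+\sum_{s<t'\le t}c^s_{t'}v_{t'}(i)=\sum_{B\ni t}g^s_{(i,B)} .
\end{equation}
Its \emph{energy} is $\sum_t(c^s_t)^2+\sum_e(g^s_e)^2$.
}\end{definition}

One should think of a unit error at job $s$ that shifts each later job $t$ by $c^s_t$, while the registers hold the resulting imbalance. Given a route for every job, we collect the coefficients in vectors $c_t=(c^s_t)_s$ and $g_e=(g^s_e)_s$ in $\R^n$, where $c^s_t=0$ for $s\ge t$.

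\begin{theorem}\label{thm:route}
There is an absolute constant $C_1\ge1$ such that the following holds for vectors of the form~\eqref{eq:normal}. Let $\kappa\in[2/Q,1]$ and $A=C_1\kappa^{-1}\ln Q$. Then the jobs have routes, each of energy at most $Q^{40}$, such that for all $i$ and $t$,
\begin{equation}\label{eq:primal}
\|c_t\|\le\kappa\qquad\text{and}\qquad\sum_{B\ni t}\|g_{(i,B)}\|\le A .
\end{equation}
\end{theorem}

The following lemma turns routes into signs.

\begin{lemma}\label{lem:sign}
There is an absolute constant $C_2\ge 1$ with the following property. Let $D\ge2$, and let $\mathcal F$ be a finite family of vectors in the unit ball of $\R^n$ with $\sum_{b\in\mathcal F}b(s)^2\le D$ for each $s$. Let $H_s:\R^{s-1}\to[-\frac12,\frac12]$, $s\in[n]$, be arbitrary functions. Then there is $x\in\R^n$ such that
\begin{equation}\label{eq:shift}
x_s+H_s(x_1,\dots,x_{s-1})\in\{-1,1\}\qquad\text{for all }s,
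\end{equation}
and $|\ip bx|\le C_2\sqrt{\ln D}$ for all $b\in\mathcal F$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Let $D=Q^{42}$, $T_0=C_2\sqrt{\ln D}$ and $\kappa=1/(2T_0)$, and take the routes from Theorem~\ref{thm:route}. Let $\mathcal F$ consist of the vectors $c_t/\kappa$ and $g_e/\max\{\|g_e\|,1/Q\}$. These lie in the unit ball, and the energy bound gives $\sum_{b\in\mathcal F}b(s)^2\le Q^2\cdot Q^{40}=D$.

The value $\ip{c_t}x$ depends only on $x_1,\dots,x_{t-1}$. Let $H_t$ be this value clipped to $[-\frac12,\frac12]$, and take $x$ from Lemma~\ref{lem:sign}. Then $|\ip{c_t}x|\le\kappa T_0=\frac12$, so the clipping has no effect, and $\eps_t=x_t+\ip{c_t}x$ is a sign. Multiplying~\eqref{eq:route} by $x_s$ and summing over $s$ gives
\[
\Big|\sum_{t'\le t}\eps_{t'}v_{t'}(i)\Big|=\Big|\sum_{B\ni t}\ip{g_{(i,B)}}x\Big|\le T_0\sum_{B\ni t}\Big(\|g_{(i,B)}\|+\frac1Q\Big)\le T_0(A+1).
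\]
The right side is $O(T_0^2\ln Q)=O((\log\log n)^2)$.
\end{proof}

\section{Signing with shifts}\label{sec:sign}

We prove Lemma~\ref{lem:sign} in two steps. First we find signs from any density that is nearly invariant under translations, and then we construct such a density.

\subsection{From a density to signs}

The next lemma is the splitting argument of~\cite{KL26}, with enough room left for shifts as in~\cite{OAI26}. Densities on $\R^d\times\{0,1\}^k$ are taken with respect to Lebesgue measure times counting measure.

\begin{lemma}\label{lem:split}
Let $f$ be a probability density on $\R^d\times\{0,1\}^k$ with mean $\mu$ that vanishes outside a compact convex set $\mathcal K\subseteq\R^{d+k}$. Let $u_1,\dots,u_n\in\R^d\times\{0\}^k$ satisfy $\|f-f(\cdot+5u_s)\|_1\le2/5$. Then for any functions $H_s$ as in Lemma~\ref{lem:sign}, some $x$ satisfies~\eqref{eq:shift} and $\mu+\sum_sx_su_s\in\mathcal K$.
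\end{lemma}
\begin{proof}
We use induction on $n$, for all $k$ at once. For $n=0$ the claim is that $\mu\in\mathcal K$, which holds by convexity. Otherwise let $u=\frac52u_n$ and define a density with one more binary coordinate by
\[
f'(y,0)=\tfrac12\max\{f(y+u),f(y-u)\},\qquad f'(y,1)=\tfrac12\min\{f(y+u),f(y-u)\}.
\]
Its mean is $(\mu,\beta)$, where $\beta=\frac12\big(1-\frac12\|f-f(\cdot+2u)\|_1\big)\ge\frac25$. Sorting two pairs of numbers does not increase their $\ell_1$-distance, so $f'$ satisfies the hypothesis for $(u_1,0),\dots,(u_{n-1},0)$. Moreover, $f'$ vanishes outside the compact convex set
\[
\mathcal K'=\big\{(y,z):\ z\in[0,1],\text{ and }y+[\tau-z,\tau+z]\,u\subseteq\mathcal K\text{ for some }|\tau|\le1-z\big\}.
\]
By induction there are $x_1,\dots,x_{n-1}$ that satisfy~\eqref{eq:shift} and for which $y=\mu+\sum_{s<n}x_su_s$ has $(y,\beta)\in\mathcal K'$. Thus $y+I u_n\subseteq\mathcal K$ for a closed interval $I\subseteq[-\frac52,\frac52]$ of length $5\beta\ge2$. The interval $I+H_n(x_1,\dots,x_{n-1})$ lies in $[-3,3]$, so it contains $1$ or $-1$. This determines a suitable $x_n\in I$.
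\end{proof}

\subsection{Constructing the density}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
Discard zero vectors from $\mathcal F$ and add the standard basis vectors, which increases $D$ by one. Choose $T=O(\sqrt{\ln D})$ so that $20(D+1)e^{-T^2/800}\le1/400$. Define
\[
\chi(y)=\begin{cases}1&\text{if }|y|\le T,\\ \cos^2\big(\frac\pi2(|y|-T)\big)&\text{if }T<|y|<T+1,\\0&\text{otherwise,}\end{cases}
\qquad\qquad f(x)\propto e^{-\|x\|^2/800}\prod_{b\in\mathcal F}\chi(\ip bx).
\]
The density $f$ is even and vanishes outside the compact convex set $\mathcal K$ of points with $|\ip bx|\le T+1$ for all $b\in\mathcal F$. The function $V=-\ln\chi$ is convex. Its second derivative is $0$ for $|y|<T$ and $\pi^2/(2\chi(y))$ for $T<|y|<T+1$.

Since $f$ has compact support and a Lipschitz gradient, $\int\partial_s^2f=0$. Therefore
\begin{equation}\label{eq:fisher}
\int_{f>0}\frac{(\partial_sf)^2}f=\E_f\big[-\partial_s^2\ln f\big]=\frac1{400}+\sum_{b\in\mathcal F}b(s)^2\,\E_f\big[V''(\ip bx)\big].
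\end{equation}
Fix $b$. Under $f$, the density of $\ip bx$ is proportional to $\chi\gamma q$. Here $\gamma$ is the density of $N(0,400\|b\|^2)$, and $q(y)$ is the Gaussian expectation of the other factors $\chi$, conditioned on $\ip bx=y$. The function $q$ is even. It is log-concave by Pr\'ekopa's theorem that marginals of log-concave functions are log-concave~\cite{Pre73}. Hence it is non-increasing in $|y|$, and
\[
\E_f\big[V''(\ip bx)\big]\le\frac{\pi^2}2\cdot\frac{\int_{|y|>T}\gamma q}{\int_{|y|\le T}\gamma q}\le\frac{\pi^2}2\cdot\frac{\int_{|y|>T}\gamma}{\int_{|y|\le T}\gamma}\le20e^{-T^2/800}.
\]
So~\eqref{eq:fisher} is at most $1/200$. By Cauchy--Schwarz,
\[
\|f-f(\cdot+5\ue_s)\|_1\le5\|\partial_sf\|_1\le5/\sqrt{200}<2/5 .
\]
Lemma~\ref{lem:split} with $u_s=\ue_s$ and $\mu=0$ now gives a point $x\in\mathcal K$ that satisfies~\eqref{eq:shift}.
\end{proof}

\section{The dual of the routing problem}\label{sec:dual}

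It remains to prove Theorem~\ref{thm:route}. We assume that the required routes do not exist, and we reach a contradiction at the end of Section~\ref{sec:potential}.

\subsection{A dual solution}

For weights $w_{i,t}\ge0$, write $W=\sum_{i,t}w_{i,t}$ and $w_{(i,B)}=\sum_{t\in B}w_{i,t}$.

\begin{lemma}\label{lem:dual}
There are weights $w_{i,t}\ge0$ and $\rho_t\ge0$, a set $S\subseteq[n]$, and for each $s\in S$ vectors $\phi^s(1),\dots,\phi^s(n+1)\in\R^m$ with $\phi^s(n+1)=0$, such that the following holds. The \emph{gains} $\Delta_s=\ip{v_s}{\phi^s(s)}$ are positive, and
\begin{equation}\label{eq:gamma}
\Gamma:=\sum_{s\in S}\Delta_s>AW+\kappa\sum_t\rho_t .
\end{equation}
Moreover, there are error vectors $\eta^s$, indexed by the registers and the jobs $t>s$, with $\|\eta^s\|\le Q^{-20}\Delta_s$ and
\begin{align}
\sum_{s\in S}\big(\phi^s_i(t_1)-\phi^s_i(t_2+1)-\eta^s_e\big)^2&\le w_e^2&&\text{for each register }e=(i,[t_1,t_2]),\label{eq:dreg}\\
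\sum_{s\in S,\,s<t}\big(\ip{v_t}{\phi^s(t)}-\eta^s_t\big)^2&\le\rho_t^2&&\text{for each job }t.\label{eq:djob}
\end{align}
\end{lemma}
\begin{proof}
The set $F_s$ of routes for $s$ of energy at most $Q^{40}$ is compact and convex. It contains a route of energy at most $2Q$: take $c^s=0$ and store $v_s$ on a dyadic partition of $[s,n]$. By assumption, the convex inequalities~\eqref{eq:primal} have no solution in $F=\prod_sF_s$. The minimax theorem then gives non-negative weights with
\[
\min_F\Big(\sum_ew_e\|g_e\|+\sum_t\rho_t\|c_t\|\Big)>AW+\kappa\sum_t\rho_t .
\]
Write each norm as a maximum of linear functions and apply the minimax theorem again. We obtain vectors $\alpha_e,\alpha_t\in\R^n$ with $\|\alpha_e\|\le w_e$ and $\|\alpha_t\|\le\rho_t$ such that the left side equals $\sum_s\mu_s$, where
\[
\mu_s=\min_{F_s}\Big(\sum_e\alpha^s_eg^s_e+\sum_{t>s}\alpha^s_tc^s_t\Big).
\]
Let $S=\{s:\mu_s>0\}$ and fix $s\in S$. Attach multipliers $\lambda_{i,t}$ to the equations~\eqref{eq:route}, and put $\phi^s_i(t)=\sum_{t'\ge t}\lambda_{i,t'}$. The Lagrangian is $\Delta_s+\sum_{t>s}\eta^s_tc^s_t-\sum_e\eta^s_eg^s_e$, where
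\[
\eta^s_t=\ip{v_t}{\phi^s(t)}+\alpha^s_t,\qquad\eta^s_e=\phi^s_i(t_1)-\phi^s_i(t_2+1)-\alpha^s_e\quad\text{for }e=(i,[t_1,t_2]).
\]
Its minimum over the ball of radius $Q^{20}$ is $\Delta_s-Q^{20}\|\eta^s\|$. The route above lies in the interior of this ball, so by Slater's condition some multipliers make this minimum equal to $\mu_s$. For these, $\Delta_s\ge\mu_s>0$ and $\|\eta^s\|\le Q^{-20}\Delta_s$, and~\eqref{eq:gamma} follows. The bounds on $\|\alpha_e\|$ and $\|\alpha_t\|$ give~\eqref{eq:dreg} and~\eqref{eq:djob}.
\end{proof}

Note that $W\le\Gamma$. We will show that $\Gamma=O(\kappa^{-1}\ln Q)\cdot W$ with an absolute constant, which contradicts~\eqref{eq:gamma} when $C_1$ is large.

\subsection{Reducing to separated levels}

We view $(\phi^s_i(t))_s$ as the position of machine $i$ at time $t$. Up to the errors, \eqref{eq:dreg} bounds the speed of the machine, and~\eqref{eq:djob} says that the two machines of job $t$ have nearly proportional positions in the coordinates $s<t$. We now sort the coordinates by gain and remove the errors.

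Let $w_i$ be the measure on $[1,n+1]$ that spreads $w_{i,t}$ uniformly over $[t,t+1]$. For a vector $y$ indexed by jobs, $y_{<t}$ is its restriction to the jobs $s<t$.

\begin{lemma}\label{lem:levels}
There are disjoint sets $S_1,\dots,S_K\subseteq S$ with $K\le Q$, scales $R_k\ge\Gamma/(4n)$, right-continuous trajectories $X^k_i:[1,n+1]\to\R^{S_k}$, and a set of \emph{good} jobs in $\bigcup_kS_k$ of total gain at least $\Gamma/100$, with the following properties.
\begin{enumerate}
\item[(i)] $R_{k+1}\le Q^{-30}R_k$, and $R_k/Q<\Delta_t\le R_k$ for $t\in S_k$.
\item[(ii)] $X^k_i(n+1)=0$ and $\|X^k_i(\theta)\|\le8nR_k$. The trajectories of level $k$ have at most $Q^{-12}\Gamma/R_k$ jumps in total, and between jumps $\|X^k_i(\theta)-X^k_i(\theta')\|\le2w_i([\theta,\theta'])$.
\item[(iii)] For a good job $t\in S_k$, the vectors $y^\ell=a_tX^\ell_{i_t}(t)-b_tX^\ell_{j_t}(t)$ satisfy
\[
y^k_t\ge\Delta_t/2,\qquad\|y^k_{<t}\|\le5\Delta_t/\kappa,\qquad\|y^\ell_{<t}\|\le Q^{-12}R_\ell\quad\text{for all }\ell<k .
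\]
\end{enumerate}
\end{lemma}
\begin{proof}
Discard the jobs $t\in S$ with $\Delta_t<\Gamma/(4n)$ or $\rho_t>4\Delta_t/\kappa$. By~\eqref{eq:gamma}, their total gain is at most $\Gamma/2$. Group the others by the integer $q\ge0$ with $\Delta_t\in(\Gamma Q^{-q-1},\Gamma Q^{-q}]$. Keep the residue class of $q$ modulo $30$ with the largest total gain, which is at least $\Gamma/60$. Let $S_1,\dots,S_K$ be its non-empty classes and $R_1>\dots>R_K$ the corresponding values $\Gamma Q^{-q}$. Then (i) holds and $K=O(\log n)$.

Call a register or job $e$ \emph{$k$-bad} if $\sum_{s\in S_k}(\eta^s_e)^2>Q^{-28}R_k^2$, where undefined entries count as zero. Since $\sum_{s\in S_k}\|\eta^s\|^2\le Q^{-40}R_k\Gamma$, at most $Q^{-12}\Gamma/R_k$ registers and jobs are $k$-bad. A job in $S_k$ is \emph{good} if it is not $\ell$-bad for any $\ell\le k$. The jobs that are excluded because of level $\ell$ have gain at most $R_\ell$ each. So we lose at most $KQ^{-12}\Gamma$ in total, and the good jobs have gain at least $\Gamma/100$.

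Fix $i$ and $k$, and put $Y(t)=(\phi^s_i(t))_{s\in S_k}$ and $\delta=Q^{-13}R_k$. Summing~\eqref{eq:dreg} over a dyadic partition of $[t,n]$ gives
\[
\|Y(t)\|\le W+Q\cdot Q^{-20}\Gamma\le2\Gamma\le8nR_k .
\]
For each $k$-bad register $(i,B)$, mark the step $[t,t+1]$ with $t=\min B$. The marked steps split $\{1,\dots,n+1\}$ into runs of consecutive times. If $t<t'$ are in the same run, then no dyadic interval in $[t,t'-1]$ gives a $k$-bad register of $i$. Hence
\[
\|Y(t)-Y(t')\|\le w_i([t,t'])+\delta .
\]
In each run choose a maximal set of times whose mutual $w_i$-distances are at least $\delta$, and include $n+1$ in the last run. On this set $Y$ is $2$-Lipschitz with respect to $w_i$. Let $X^k_i$ agree with $Y$ there and interpolate linearly with respect to $w_i$. Before the first and after the last chosen time of a run, keep it constant, and let it jump at the midpoints of the marked steps. This gives (ii).

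Every integer time is within $w_i$-distance $\delta$ of a chosen time in its run, so $\|X^k_i(t)-Y(t)\|\le4\delta$. For a good job $t\in S_k$ and $\ell\le k$, this and~\eqref{eq:djob} give
\[
y^k_t\ge\Delta_t-8Q^{-13}R_k\qquad\text{and}\qquad\|y^\ell_{<t}\|\le\rho_t+9Q^{-13}R_\ell .
\]
Now (iii) follows from (i) and $\rho_t\le4\Delta_t/\kappa\le2QR_k$.
\end{proof}

\section{Bounding the dual}\label{sec:potential}

We let the time $\theta$ run backwards from $n+1$ to $1$. At time $\theta$ only the coordinates $s\le\theta$ are present, and \emph{truncating} a vector means deleting the others. We will define a potential that drops when the coordinate of a good job is deleted and that grows slowly when machines move.

The difficulty is that a machine can move on all $K$ levels at once, while $W$ pays for this only once. To deal with it, we compare machines on level $k$ only if their positions on the earlier levels are nearly proportional. A machine will then have to pay on level $k$ only if its group splits there.

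\subsection{Grouping the machines}

All piecewise constant functions of $\theta$ below are taken to be right-continuous.

\paragraph{Snapshots and sizes.}
Fix $i$ and $k$. Going backwards, cut the time axis at each jump of $X^k_i$, and whenever the $w_i$-measure since the last cut reaches $Q^{-12}R_k/2$. On each piece let the \emph{snapshot} $\hat X^k_i$ be a fixed value that $X^k_i$ takes there. On the piece containing $n+1$ we choose zero. Then $\|\hat X^k_i-X^k_i\|\le Q^{-12}R_k$ at all times, and level $k$ has at most $3Q^{12}\Gamma/R_k$ cuts over all machines.

Let $x^k_i(\theta)$ be the truncated snapshot. Its \emph{size} $h^k_i(\theta)$ is zero if $\|x^k_i\|<Q^{-4}R_k$. Otherwise it is $\|x^k_i\|$ rounded down to a number of the form $Q^{-4}R_k(1+Q^{-8})^q$ with integer $q\ge0$. The size takes at most $Q^9$ values and is monotone on each piece.

An \emph{event} of machine $i$ on level $k$ is a cut or a change of size. By the above, over all machines,
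\begin{equation}\label{eq:events}
\text{there are at most $2Q^{22}\Gamma/R_k$ events on the levels $1,\dots,k$.}
\end{equation}

\paragraph{Anchors.}
Choose $\tau_k\in(0,Q^{-2}R_k]$ for each $k$, and $\beta\in[0,1)$, all uniformly and independently. The \emph{anchor} $k_i=k_i(\theta)$ of machine $i$ is the first level $k$ with $h^k_i\ge\tau_k$, or $\infty$ if there is none. If it is finite, we write
\[
h^{k_i}_i=u_i\cdot8^{q_i+\beta}\qquad\text{with }u_i\in[1,8)\text{ and }q_i\in\mathbb Z .
\]

\paragraph{Cells.}
For $k>k_i$, put $z^k_i=(Q^2R_ku_i,\ x^k_i)$. We call the additional first entry \emph{entry zero}; truncation never deletes it. The \emph{centers} of level $k$ are the untruncated vectors $(Q^2R_ku_i(\theta),\hat X^k_i(\theta))$, over all $i$ and $\theta$ with $k_i(\theta)<k$. By~\eqref{eq:events} and $\Gamma/R_k\le4n$, there are at most $n^2$ centers.

For a center $\zeta$, let $d_i(\zeta)$ be $1/u_i$ times the distance from $z^k_i$ to the line spanned by the truncation of $\zeta$. Define the weight
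\[
\omega_i(\zeta)=\max\big\{\exp(-Q^3d_i(\zeta)/R_k)-n^{-2},\ 0\big\}.
\]
Some center has $d_i(\zeta)=0$, so $\frac12\le\sum_\zeta\omega_i(\zeta)\le n^2$. Also, $\omega_i(\zeta)>0$ implies $d_i(\zeta)\le Q^{-2}R_k$.

For each level that has centers, draw one infinite sequence of independent uniform pairs $(\zeta,y)$, where $\zeta$ is a center and $y\in[0,1]$. The same sequence is used for all machines and times. The level-$k$ \emph{cell} of machine $i$ is the center in the first pair with $y<\omega_i(\zeta)$. Two weight functions $\omega,\omega'$ select the same cell if the first pair accepted by either is accepted by both. So
\begin{equation}\label{eq:corr}
\Pr[\text{$\omega$ and $\omega'$ select different cells}]\le\frac{\sum_\zeta|\omega(\zeta)-\omega'(\zeta)|}{\sum_\zeta\max\{\omega(\zeta),\omega'(\zeta)\}} .
\end{equation}

\paragraph{Groups and rows.}
Let $1\le k\le K+1$. If $k_i\ge k$, the level-$k$ \emph{label} of machine $i$ is ``ground''. Otherwise it consists of $k_i$, $q_i$, and the cells of $i$ on the levels strictly between $k_i$ and $k$. The machines with a common label form a level-$k$ \emph{group}.

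For $k\le K$, the \emph{row} $Z^k_i(\theta)$ is the truncation of $X^k_i(\theta)$, together with an entry zero. This entry is $Q^2R_ku_i$ if $k_i<k$, and $0$ otherwise.

\medskip
The next three lemmas show that the groups keep jobs together, change rarely, and consist of nearly proportional rows.

\begin{lemma}\label{lem:together}
Let $t\in S_k$ be good. With probability at least $1/16$, at time $t$ the machines $i_t$ and $j_t$ are in the same level-$k$ group and entry zero of $a_tZ^k_{i_t}-b_tZ^k_{j_t}$ has absolute value at most $\Delta_t$.
\end{lemma}
\begin{proof}
We drop the subscript $t$ from $a,b,i,j$. For $\ell<k$, Lemma~\ref{lem:levels}(iii) gives
\begin{equation}\label{eq:close}
\|ax^\ell_i-bx^\ell_j\|\le3Q^{-12}R_\ell .
\end{equation}
Let $h\ge h'$ be the two sizes on level $\ell$. If $h'=0$, then~\eqref{eq:close} implies $h\le3Q^{-4}R_\ell$. If $h'>0$, it implies
\begin{equation}\label{eq:sizes}
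|ah^\ell_i-bh^\ell_j|\le4Q^{-8}h,\qquad\text{and hence}\qquad h\le\tfrac52h' .
\end{equation}
In both cases, the probability that exactly one size reaches $\tau_\ell$ is at most $3Q^{-2}$ plus twice the probability that both do.

Consider the first level $\ell<k$ on which a size reaches its threshold. Let $\pi_1$ and $\pi_2$ be the probabilities that one or both do so there, and let $\pi_0$ be the probability that there is no such level. The thresholds are independent, so $\pi_1\le2\pi_2+3/Q$. It follows that $\pi_0+\pi_2\ge1/4$. If there is no such level, both machines have the ground label and the claim holds.

Now condition on the thresholds and suppose that $k_i=k_j<k$. By~\eqref{eq:sizes}, we have $q_i=q_j$ with probability at least $1-\log_8\frac52\ge\frac12$. Condition on such a $\beta$ as well. Then~\eqref{eq:sizes} gives $|au_i-bu_j|\le32Q^{-8}$, so the entry zero in question has absolute value at most $32Q^{-6}R_k\le\Delta_t$.

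It remains to compare the cells on a level $\ell$ with $k_i<\ell<k$. By~\eqref{eq:close}, $\|az^\ell_i-bz^\ell_j\|\le33Q^{-6}R_\ell$. For each center $\zeta$ this yields $au_id_i(\zeta)\le bu_jd_j(\zeta)+33Q^{-6}R_\ell$, and so
\[
d_i(\zeta)\le(1+64Q^{-8})\,d_j(\zeta)+66Q^{-6}R_\ell .
\]
If $\omega_j(\zeta)>0$, then $d_i(\zeta)-d_j(\zeta)\le67Q^{-6}R_\ell$, and therefore
\[
\omega_j(\zeta)-\omega_i(\zeta)\le67Q^{-3}\big(\omega_j(\zeta)+n^{-2}\big).
\]
The same holds with $i$ and $j$ exchanged. There are at most $n^2$ centers and the total weights are at least $\frac12$, so~\eqref{eq:corr} is at most $402Q^{-3}$. By a union bound over the levels, all cells agree with probability at least $\frac12$. Altogether the probability is at least $\frac14\cdot\frac12\cdot\frac12$.
\end{proof}

\begin{lemma}\label{lem:changes}
For $2\le k\le K$, the expected number of times that some machine changes its level-$k$ label or entry zero of its level-$k$ row, counted over all machines, is at most $Q^{24}\Gamma/R_{k-1}$. For $k=1$ there are no such changes.
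\end{lemma}
\begin{proof}
On level $1$ all labels are ground. For $k\ge2$, a change requires an event or a change of cell on some level $\ell<k$.

Condition on the thresholds and on $\beta$. Consider a maximal time interval in which machine $i$ has $k_i<\ell$ and has no event on the levels $1,\dots,\ell$. In this interval $u_i$ and $\hat X^\ell_i$ are constant, and only the truncation changes. Deleting a coordinate cannot increase the distance from a point to a line, so all weights $\omega_i(\zeta)$ are non-decreasing as time runs backwards. By~\eqref{eq:corr}, when their sum grows from $\Omega$ to $\Omega'$, the cell changes with probability at most $1-\Omega/\Omega'\le\ln(\Omega'/\Omega)$. The expected number of cell changes in the interval is thus at most $\ln(2n^2)$.

At time $n+1$ all anchors are infinite, so each such interval is entered through an event on one of the levels $1,\dots,\ell$. By~\eqref{eq:events}, the expected total is at most
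\[
\sum_{\ell<k}\big(1+\ln(2n^2)\big)\cdot2Q^{22}\Gamma/R_\ell\le Q^{24}\Gamma/R_{k-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:rows}
The following holds at all times, for all $i$ and all $k\le K$. If $k<k_i$, then $\|Z^k_i\|\le3Q^{-2}R_k$. If $k>k_i$, then there is a vector $\zeta$ such that every machine $j$ in the level-$(k+1)$ group of $i$ satisfies
\[
Z^k_j=\lambda_j\zeta+\nu_j\qquad\text{with}\qquad|\lambda_j-u_j|\le9Q^{-4},\qquad\|\nu_j\|\le9Q^{-2}R_k .
\]
\end{lemma}
\begin{proof}
If $k<k_i$, then entry zero vanishes and $h^k_i<\tau_k\le Q^{-2}R_k$. So $\|x^k_i\|\le2Q^{-2}R_k$, and the first claim follows.

If $k>k_i$, all machines in the group have the same level-$k$ cell. Let $\zeta$ be its truncation, scaled so that entry zero equals $Q^2R_k$. Each $z^k_j$ is within distance $8Q^{-2}R_k$ of the line spanned by $\zeta$, and $\|Z^k_j-z^k_j\|\le Q^{-12}R_k$. This gives the bound on $\nu_j$. Comparing entry zero gives the bound on $\lambda_j$.
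\end{proof}

\subsection{The potential}

For a level-$k$ group $C$, let $Z_C$ be the matrix with rows $Z^k_j$, $j\in C$. Define
\[
\psi_k(Z)=\int_{R_k/Q}^{QR_k}\ln\det\big(I+r^{-2}Z^\top Z\big)\,dr,\qquad\qquad\Psi=\sum_{k=1}^K\ \sum_{\text{level-$k$ groups }C}\psi_k(Z_C).
\]
The potential $\Psi$ is non-negative, and it is zero at time $n+1$. By the matrix determinant lemma, deleting a row or a column never increases $\psi_k$. At an integer time $t$, we first delete coordinate $t$, keeping the groups of time $t$, and make any other updates afterwards.

\begin{lemma}\label{lem:drop}
Deleting the coordinate of a good job $t$ decreases $\Psi$ by at least $\kappa\Delta_t/3200$ in expectation.
\end{lemma}
\begin{proof}
Let $t\in S_k$ and suppose that the event of Lemma~\ref{lem:together} occurs. Let $C$ be the group of $i_t$ and $j_t$, and let $v$ be the restriction of $v_t$ to $C$. Write $y$ for column $t$ of $Z_C$ and $Z'$ for the matrix of the remaining columns. By Lemmas~\ref{lem:levels}(iii) and~\ref{lem:together},
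\[
\ip vy\ge\Delta_t/2,\qquad\|Z'^\top v\|^2\le26\Delta_t^2/\kappa^2,\qquad\|v\|^2\le2 .
\]
Deleting $y$ decreases the integrand of $\psi_k$ by
\[
\ln\big(1+y^\top(r^2I+Z'Z'^\top)^{-1}y\big)\ge\ln\Big(1+\frac{\ip vy^2}{r^2\|v\|^2+\|Z'^\top v\|^2}\Big),
\]
where the inequality is Cauchy--Schwarz. For $r\in[\Delta_t/\kappa,2\Delta_t/\kappa]$, this is at least $\ln(1+\kappa^2/136)\ge\kappa^2/200$. These values of $r$ lie in the range of integration, because $\kappa\in[2/Q,1]$. So $\Psi$ drops by at least $\kappa\Delta_t/200$, and this happens with probability at least $1/16$.
\end{proof}

We now come to the central estimate. Let $\nabla^k_i$ be the gradient of $\psi_k(Z_C)$ with respect to the row $Z^k_i$, where $C$ is the level-$k$ group of $i$.

\begin{lemma}\label{lem:gradient}
At all times and for all random choices, every machine $i$ satisfies $\sum_{k=1}^K\|\nabla^k_i\|=O(\ln Q)$.
\end{lemma}
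\begin{proof}
Fix $k$, and write $z=Z^k_i$, $G=Z_C^\top Z_C$, $r_0=R_k/Q$ and $r_1=QR_k$. We use the ridge leverage score
\begin{equation}\label{eq:lev}
\lev(r)=z^\top(r^2I+G)^{-1}z=\min_{\xi\in\R^C}\Big(\|\xi\|^2+r^{-2}\|z-Z_C^\top\xi\|^2\Big).
\end{equation}
The gradient is $\nabla^k_i=2\int_{r_0}^{r_1}(r^2I+G)^{-1}z\,dr$. For an eigenvalue $\sigma^2$ of $G$, with $\sigma\ge0$, the inequality $r^2+\sigma^2\ge(r+\sigma)^2/2$ gives
\[
\Big(\int_{r_0}^{r_1}\frac{dr}{r^2+\sigma^2}\Big)^2\le\frac{4(r_1-r_0)^2}{(r_0+\sigma)^2(r_1+\sigma)^2}\le4\Big(\frac1{r_0^2+\sigma^2}-\frac1{r_1^2+\sigma^2}\Big).
\]
Expanding $z$ in an eigenbasis of $G$, we get
\begin{equation}\label{eq:grad}
\|\nabla^k_i\|^2\le16\big(\lev(r_0)-\lev(r_1)\big).
\end{equation}

If $k<k_i$, take $\xi=0$ in~\eqref{eq:lev}. Lemma~\ref{lem:rows} gives $\lev(r_0)\le9Q^{-2}$, so $\|\nabla^k_i\|=O(1/Q)$. If $k=k_i$, take $\xi=\ue_i$. Then $\lev(r_0)\le1$, so $\|\nabla^k_i\|\le4$.

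Now let $k>k_i$. Write $C_k$ for the level-$k$ group of $i$, and put $U_k=\sum_{j\in C_k}u_j^2$. Note that $i\in C_{k+1}\subseteq C_k$. With the notation of Lemma~\ref{lem:rows}, choose
\[
\xi_j=\frac{\lambda_i\lambda_j}{\sum_{j'\in C_{k+1}}\lambda_{j'}^2}\quad\text{for }j\in C_{k+1},\qquad\xi_j=0\quad\text{otherwise}.
\]
Then $\|\xi\|^2\le u_i^2/U_{k+1}+O(Q^{-4})$ and $\|\xi\|_1\le\lambda_i/\min_j\lambda_j\le9$. The multiples of $\zeta$ cancel in $z-Z_C^\top\xi$. What remains is $\nu_i-\sum_j\xi_j\nu_j$, which has norm at most $90Q^{-2}R_k$. Hence
\[
\lev(r_0)\le u_i^2/U_{k+1}+O(Q^{-2}).
\]
For a lower bound on $\lev(r_1)$, apply Cauchy--Schwarz with the unit vector $\ue_0$ of entry zero:
\[
\lev(r_1)\ge\frac{\ip z{\ue_0}^2}{\ue_0^\top(r_1^2I+G)\ue_0}=\frac{u_i^2}{Q^{-2}+U_k}\ge\frac{u_i^2}{U_k}-Q^{-2}.
\]
Since $u_i<8$, it follows from~\eqref{eq:grad} that
\[
\|\nabla^k_i\|\le32\sqrt{1/U_{k+1}-1/U_k}+O(1/Q).
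\]

It remains to sum the square roots. The groups are nested and each $u_j$ is at least one. So the distinct values $V_1<V_2<\cdots$ among the $U_k$ satisfy $V_p\ge p$, and there are at most $K+1$ of them. For each $q\ge0$, Cauchy--Schwarz and telescoping give
\[
\sum_{2^q\le p<2^{q+1}}\sqrt{1/V_p-1/V_{p+1}}\le\sqrt{2^q/V_{2^q}}\le1,
\]
where the sum runs over those $p$ for which $V_{p+1}$ exists. The square roots therefore add up to at most $1+\log_2K$. As $K\le Q$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:route}]
The potential starts at zero and stays non-negative, so its total decrease is at most its total increase. By Lemma~\ref{lem:drop}, the expected decrease due to the good jobs is at least $\kappa\Gamma/320000$. The potential can increase in two ways.

First, the rows move continuously. By Lemma~\ref{lem:levels}(ii), each row of machine $i$ has speed at most $2$ with respect to $w_i$. By Lemma~\ref{lem:gradient}, this contributes $O(\ln Q)\cdot W$ in total.

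Second, a row can jump, or change its group or its entry zero. We treat this as deleting the old row and inserting the new one. A level-$k$ row $z$ has norm at most $(8Q^2+8n)R_k$, so its insertion increases $\psi_k$ by at most
\[
QR_k\ln\big(1+Q^2\|z\|^2/R_k^2\big)\le Q^2R_k .
\]
By Lemmas~\ref{lem:levels} and~\ref{lem:changes}, the expected cost of all insertions on level $k$ is at most
\[
Q^2R_k\cdot\big(Q^{-12}+Q^{24}\cdot Q^{-30}\big)\Gamma/R_k\le2Q^{-4}\Gamma .
\]
Summing over the $K\le Q$ levels, we conclude that
\[
\kappa\Gamma/320000\le O(\ln Q)\cdot W+2Q^{-3}\Gamma .
\]
Since $\kappa\ge2/Q$, the last term is at most half of the left side. Thus $\Gamma=O(\kappa^{-1}\ln Q)\cdot W$, with a constant that does not depend on $C_1$. For $C_1$ large enough this contradicts~\eqref{eq:gamma}, so the required routes exist.
\end{proof}

This completes the proof of Theorem~\ref{thm:disc}, and with it the proof of Theorem~\ref{thm:flow}.

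\begin{thebibliography}{BLRT26}

\bibitem[AA26]{AA26}
Ishaq Aden-Ali. Optimal online discrepancy minimization in linear time. arXiv:2607.04388, 2026.

\bibitem[ALS21]{ALS21}
Ryan Alweiss, Yang P. Liu, and Mehtaab Sawhney. Discrepancy minimization via a self-balancing walk. In \emph{Proceedings of STOC}, 2021.

\bibitem[AT26]{AT26}
Dylan J. Altschuler and Konstantin Tikhomirov. Online Beck--Fiala down to logarithmic sparsity. arXiv:2607.14238, 2026.

\bibitem[Ban12]{Ban12}
Wojciech Banaszczyk. On series of signed vectors and their rearrangements. \emph{Random Struct. Algorithms}, 40(3):301--316, 2012.

\bibitem[Bar96]{Bar96}
Yair Bartal. Probabilistic approximations of metric spaces and its algorithmic applications. In \emph{Proceedings of FOCS}, 1996.

\bibitem[BK15]{BK15}
Nikhil Bansal and Janardhan Kulkarni. Minimizing flow-time on unrelated machines. In \emph{Proceedings of STOC}, pages 851--860, 2015.

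\bibitem[BLRT26]{BLRT26}
Krist\'of B\'erczi, Siyue Liu, Victor Reis, and Jakub Tarnawski. Weighted equitability and matroid-constrained discrepancy. arXiv:2608.13983, 2026.

\bibitem[Bro97]{Bro97}
Andrei Z. Broder. On the resemblance and containment of documents. In \emph{Proceedings of Compression and Complexity of Sequences}, 1997.

\bibitem[BRS22]{BRS22}
Nikhil Bansal, Lars Rohwedder, and Ola Svensson. Flow time scheduling and prefix Beck-Fiala. In \emph{Proceedings of STOC}, 2022. Section numbers refer to the arXiv version.

\bibitem[GFL26]{GFL26}
Shengtao Guo, Ethan X. Fang, and Junwei Lu. Vector balancing and directional total variation. Preprint, 2026.

\bibitem[GK07]{GK07}
Naveen Garg and Amit Kumar. Minimizing average flow-time: Upper and lower bounds. In \emph{Proceedings of FOCS}, pages 603--613, 2007.

\bibitem[GKM08]{GKM08}
Naveen Garg, Amit Kumar, and V. N. Muralidhara. Minimizing total flow-time: The unrelated case. In \emph{Proceedings of ISAAC}, pages 424--435, 2008.

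\bibitem[Kin26]{Kin26}
Shiva Kintali. On the fixed-order strong Koml\'os conjecture. Preprint, 2026.

\bibitem[KL26]{KL26}
Sankeerth Rao Karingula and Shachar Lovett. An elementary proof of the Koml\'os conjecture. arXiv:2609.20979, 2026.

\bibitem[KT02]{KT02}
Jon Kleinberg and \'Eva Tardos. Approximation algorithms for classification problems with pairwise relationships: Metric labeling and Markov random fields. \emph{J. ACM}, 49(5):616--639, 2002.

\bibitem[Lei26]{Lei26}
Yuhao Lei. Online carpooling against an oblivious adversary. arXiv:2611.00388, 2026.

\bibitem[LR26]{LR26}
Siyue Liu and Victor Reis. Weighted chairman assignment and flow-time scheduling. In \emph{Proceedings of ITCS}, 2026.

\bibitem[LST90]{LST90}
Jan Karel Lenstra, David B. Shmoys, and \'Eva Tardos. Approximation algorithms for scheduling unrelated parallel machines. \emph{Math. Program.}, 46:259--271, 1990.

\bibitem[LSV86]{LSV86}
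L\'aszl\'o Lov\'asz, Joel Spencer, and Katalin Vesztergombi. Discrepancy of set-systems and matrices. \emph{Eur. J. Comb.}, 7(2):151--160, 1986.

\bibitem[MPX13]{MPX13}
Gary L. Miller, Richard Peng, and Shen Chen Xu. Parallel graph decompositions using random shifts. In \emph{Proceedings of SPAA}, 2013.

\bibitem[Ope26]{OAI26}
OpenAI. The Euclidean Steinitz--Bergstr\"om theorem. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Pr\'e73]{Pre73}
Andr\'as Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

\bibitem[SV26]{SV26}
Gleb Smirnov and Roman Vershynin. Discrepancy and Fisher information. Preprint, 2026.

\end{thebibliography}

\end{document}
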